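# Sharp fluctuations and Poisson–Dirichlet statistics for the extremes of two-dimensional internal DLA

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the extremes of internal diffusion limited aggregation on $\mathbb Z^2$. Jerison, Levine and Sheffield proved that the cluster of $\pi r^2$ particles differs from a disc by $O(\log r)$, and left open whether this order is attained. We show that the outer and the inner deviation both equal $\pi^{-1/2}(\log r-\frac34\log\log r)$ up to a tight error. The best constant in the almost sure bound is $\sqrt{2/\pi}$. At low temperature, the Gibbs measure of the arrival times on a circle has overlaps $0$ or $1$ and Poisson–Dirichlet weights. The proof represents the arrival times exactly as minima of linear forms in independent exponential variables. This opens the model to the Gibbs measure approach that Arguin and Zindy developed for a log-correlated Gaussian field.

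## 1. Introduction

This paper determines how far a planar internal DLA cluster deviates from a disc. The deviation is known to be at most logarithmic in the radius [12], and its smooth averages converge to a variant of the Gaussian free field [13]. It has therefore been expected that the logarithmic bound is sharp. The best lower bound known to us is of order $\sqrt{\log r}$ [4].

Our approach comes from the work of Arguin and Zindy [2]. They study the extremes of a log-correlated Gaussian field through its Gibbs measure. Following Bovier and Kurkova [6], they perturb the field on a band of scales, differentiate by convexity, and convert the derivative into overlaps by integration by parts. Internal DLA has no apparent disorder to perturb. We first supply one, in which the arrival times are concave and an exact integration by parts is available. The proof is outlined in Section 2.

### 1.1. Internal DLA and its lateness field

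Let $A(0)=\emptyset$. To obtain $A(n+1)$, run an independent simple random walk on $\mathbb Z^2$ from the origin, and add to $A(n)$ the first site outside $A(n)$ that it visits. Set
$$r_n=\sqrt{n/\pi},\qquad r_n^+=\max_{z\in A(n)}|z|,\qquad r_n^-=\min_{z\notin A(n)}|z|.$$
The *lateness* of a site $z$ is
$$\hat L_z=\sqrt{N_z/\pi}-|z|,\qquad N_z=\min\{n:z\in A(n)\}.$$
We mostly consider it on the discrete circle $S=S_\rho=\{\zeta\in\mathbb Z^2:\rho\le|\zeta|<\rho+1\}$.

### 1.2. Main results

Write $O_{\mathbb P}(1)$ for an asymptotically tight term, and let
$$m(r)=\frac1{\sqrt\pi}\Big(\log r-\frac34\log\log r\Big),\qquad \beta_c=2\sqrt\pi .$$

**Theorem 1.1.** *As $n\to\infty$,*
$$r_n^+=r_n+m(r_n)+O_{\mathbb P}(1),\qquad r_n^-=r_n-m(r_n)+O_{\mathbb P}(1).$$

At exceptional times the deviation is larger by a factor $\sqrt2$.

**Theorem 1.2.** *Almost surely,*
$$\limsup_{n\to\infty}\frac{r_n^+-r_n}{\log r_n}=\limsup_{n\to\infty}\frac{r_n-r_n^-}{\log r_n}=\sqrt{\frac2\pi}.$$

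To describe how the extreme sites are organized, define the partition function, the Gibbs measure and the overlap on $S$ by
$$\hat Z(\beta)=\sum_{\zeta\in S}e^{\beta\hat L_\zeta},\qquad \hat G_\beta(\zeta)=\frac{e^{\beta\hat L_\zeta}}{\hat Z(\beta)},\qquad q(\zeta,\zeta')=1-\frac{\log(|\zeta-\zeta'|\vee1)}{\log(3\rho)}.$$
Positive $\beta$ selects late sites and negative $\beta$ selects early ones. For independent samples $\zeta_1,\zeta_2,\dots$, write $q_{ij}=q(\zeta_i,\zeta_j)$.

**Theorem 1.3.** *Let $|\beta|>\beta_c$. As $\rho\to\infty$, $\log\hat Z(\beta)=|\beta|m(\rho)+O_{\mathbb P}(1)$, and the law of $q_{12}$ under $\mathbb E\hat G_\beta^{\times2}$ converges to*
$$\frac{\beta_c}{|\beta|}\,\delta_0+\Big(1-\frac{\beta_c}{|\beta|}\Big)\delta_1 .$$

For $0<\vartheta<1$, the Poisson–Dirichlet weights of parameter $\vartheta$ are the atoms of a Poisson process of intensity $s^{-\vartheta-1}ds$ on $(0,\infty)$, divided by their sum.

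**Theorem 1.4.** *Let $|\beta|>\beta_c$, and let $(\varpi_k)$ be Poisson–Dirichlet weights of parameter $\beta_c/|\beta|$. For every continuous function $F$ of the overlaps of $n$ points,*
$$\lim_{\rho\to\infty}\mathbb E\hat G_\beta^{\times n}\big[F(q_{ij})\big]=\mathbb E\sum_{k_1,\dots,k_n}\varpi_{k_1}\cdots\varpi_{k_n}F(\delta_{k_ik_j}).$$

We do not prove that the tight terms in Theorem 1.1 converge in law.

### 1.3. Relation to previous results

The model is due to Meakin and Deutch [20] and to Diaconis and Fulton [8]. Lawler, Bramson and Griffeath [16] proved that its limit shape is a ball, and Lawler [15] bounded the deviation by $r^{1/3+o(1)}$. Logarithmic and polylogarithmic upper bounds were found by Jerison, Levine and Sheffield [12] and by Asselah and Gaudillière [3]. The simulations of Friedrich and Levine [10] indicate logarithmic growth in the plane.

The form of $m(r)$ goes back to Bramson [7]. Our only input from the theory of Gaussian extremes is the freezing theorem of Madaule, Rhodes and Vargas [19]. The method of [2] has been applied to a random model of the Riemann zeta function [1]; see also [21] for the zeta function near the critical line.

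Several other ideas are borrowed. The discrete dipoles come from [12]. So does the plan of bounding early sites by means of late sites and the absence of thin tentacles; Section 3 is a local and deterministic version of that plan. Exponential clocks are a classical device [5], and the flow below with unit capacities is the divisible sandpile of Levine and Peres [18]. We are not aware of an earlier use of Lemmas 2.1 and 2.2 for internal DLA. The interpolation in Section 5 is of Kahane's type [14].

## 2. Outline of the proof

Let $B(x,j)=\{z\in\mathbb Z^2:|z-x|<j\}$, $B_j=B(0,j)$, and $\Delta f(z)=\frac14\sum_{y\sim z}f(y)-f(z)$. Unmarked sums run over $\mathbb Z^2$. We set
$$\ell=\log\rho,\qquad \mathbb A=\{p\in\mathbb Z^2:\rho/2\le|p|\le2\rho\}.$$
Constants $C$ are absolute. Constants $C_K$ and those in $O(\cdot)$ may depend on the fixed parameters $K,\lambda,\alpha,\beta$, and $\rho$ is large in terms of these.

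We often use the following area bound:
$$\text{a disc of radius }j\ge1\text{ contains at most }Cjw\text{ sites of a centred annulus of width }w\ge1.\tag{2.1}$$
Every lattice path leaving $B_\rho$ meets $S$. Hence every point of the circle of radius $\rho$ is within distance $C$ of $S$, and $|S|\asymp\rho$.

### 2.1. A family of perturbed models

A *capacity field* is a function $\omega:\mathbb Z^2\to(0,\infty)$ whose sum over every infinite connected set is infinite. For finite $A$, let $\mu_A$ be the law of the first site outside $A$ visited by the walk from $0$. Pour mass at the origin at unit rate, and let it pass through the sites that are full:
$$\nu_0=0,\qquad \frac{d}{dt}\nu_t=\mu_{A_t},\qquad A_t=\{z:\nu_t(z)=\omega_z\}.$$
The flow is piecewise linear, $A_t$ is finite and connected, and $0\le\nu_t\le\omega$. Let $T_z=T_z(\omega)$ be the time at which $z$ becomes full, and set
$$L_z=\sqrt{T_z/\pi}-|z|.$$

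Let $g_A$ be the Green function of the walk killed on leaving $A$, and let $U_t=\int_0^tg_{A_s}(0,\cdot)\,ds$. Then $U_t\ge0$, and $U_t(z)=0$ for $t\le T_z$. Since $\mu_A=\delta_0+\Delta g_A(0,\cdot)$, we have for every function $H$
$$\nu_t=t\delta_0+\Delta U_t,\qquad \sum\nu_tH=tH(0)+\sum U_t\,\Delta H.\tag{2.2}$$

**Lemma 2.1.** *Let the $\omega_z$ be independent exponential variables of mean one. Then $(A_t)$ has the law of $(A(\Pi_t))$, where $\Pi$ is an independent Poisson process of unit rate.*

*Proof.* For small $\varepsilon$ the set $\{\omega\le\varepsilon\}$ does not percolate, so $\omega$ is almost surely a capacity field. Suppose that the full set has just become $A$ and that, given the past, the residual capacities outside $A$ are independent standard exponentials. They are consumed at rates $\mu_A(z)$, which sum to one. The next site therefore has law $\mu_A$ and arrives after an independent standard exponential time. By lack of memory, the new residual capacities are again independent standard exponentials. ∎

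**Lemma 2.2.** *For every capacity field and every site $\zeta$,*
$$T_\zeta=\min\Big\{\frac{\sum\omega H_+}{H(0)}:\ H(0)>0,\ \Delta H\ge0\text{ on }\mathbb Z^2\setminus\{\zeta\}\Big\}.$$
*In particular $T_\zeta$ is increasing, homogeneous of degree one and concave in $\omega$, and $L_\zeta$ is concave.*

*Proof.* For such $H$ and $t\le T_\zeta$, (2.2) gives $tH(0)\le\sum\nu_tH\le\sum\omega H_+$. Taking $H=g_B(\cdot,\zeta)$ for a large box $B$ shows that $T_\zeta<\infty$.

Now let $A=\{z:T_z<T_\zeta\}$, and let $H(z)$ be the probability that $\zeta$ is the first site outside $A$ visited from $z$. This function is admissible. It is harmonic on the support of $U_{T_\zeta}$, and it is supported on $A\cup\{\zeta\}$, where $\nu_{T_\zeta}=\omega$. Both inequalities are then equalities at $t=T_\zeta$. ∎

Except in Section 3, $\omega$ is the exponential field and $\xi=\omega-1$. We realize internal DLA so that $N_z=\Pi_{T_z}$. We shall use
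$$\mathbb E[\xi_z\Psi]=\mathbb E[\omega_z\partial_z\Psi],\qquad \log\mathbb Ee^{\sum k\xi}=\tfrac12\sum k^2+O\Big(\sum|k|^3\Big).\tag{2.3}$$
Here $\partial_z=\partial/\partial\omega_z$. The first identity holds for bounded $\Psi$ that is locally Lipschitz in $\omega_z$, provided the right side is integrable. The second holds for finitely supported $k$ with $|k|\le\frac12$.

### 2.2. The linear field

Let $a$ be the potential kernel, so that $\Delta a=\delta_0$, and fix $K\ge10$. For $p\ne0$, let $\sigma_p$ be a probability measure on the corners of a unit lattice square whose barycentre is $p+Kp/|p|$. Define
$$H_p(z)=\frac1{2K}\Big(\sum_y\sigma_p(y)a(z-y)-a(z-p)\Big)-\frac1{2\pi|p|},\qquad h_p=(H_p)_+ .$$
Then $\Delta H_p=(\sigma_p-\delta_p)/(2K)$. The function $H_p$ approximates the Poisson kernel
$$P_p(z)=\frac{|p|^2-|z|^2}{2\pi|p|\,|z-p|^2},\qquad P_p(p):=0 .$$
For $\zeta\in S$ and $0<\alpha<1$, let $f_\zeta=h_\zeta\mathbf 1\{|z|<\rho-\rho^{1-\alpha}\}$. The *linear field* and its part at scales up to $\alpha$ are
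$$X_p=\sum\xi h_p,\qquad X_\zeta(\alpha)=\sum\xi f_\zeta .$$
Finally, let $\bar h=\max_{\zeta\in S}h_\zeta$. The next lemma is proved in the Appendix.

**Lemma 2.3.** *Let $p,p'\in\mathbb A$ and $D=|p-p'|$.*

(a) *We have $|H_p|\le\delta:=CK^{-1}\log K$, and*
$$|H_p(z)-P_p(z)|\le C_K(1+|z-p|)^{-2},\qquad h_p(z)\le C_K(1+|z-p|)^{-1}.$$
*If $||z|-|p||>C_K$, then $H_p(z)$ has the sign of $|p|-|z|$.*

(b) *For $0\le s\le3\rho$ and $0\le d\le|p|/2$,*
$$\pi s^2H_p(0)=\frac{s^2}{2|p|}+O(1),\qquad \sum h_p=\frac{|p|}2+O(1),\qquad \sum_{|z|\ge|p|-d}h_p(z)\le d+C_K .$$

(c) *For $\zeta,\zeta'\in S$,*
$$\sum h_ph_{p'}=\frac1{2\pi}\log\frac\rho{1+D}+O(1),\qquad \sum f_\zeta h_{\zeta'}=\sum f_\zeta f_{\zeta'}=\frac\ell{2\pi}\big(\alpha\wedge q(\zeta,\zeta')\big)+O(1).$$

(d) *With $g=|h_p-h_{p'}|$,*
$$\sum g^2+\sum g\bar h\le C_K\log^2(2+D),\qquad\sum g\le C_KD\ell,\qquad\sum h_p^2\,\bar h\le C_K .$$

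Since $s^2/(2|p|)=|p|/2+(s-|p|)+(s-|p|)^2/(2|p|)$, Lemma 2.2 and (b) give, for every capacity field,
$$p\in\mathbb A,\quad s\le3\rho,\quad \pi s^2\le T_p\quad\Longrightarrow\quad s\le|p|+X_p+C_K .\tag{2.4}$$
The first proposition gives a converse, with an error that is of order one under the Gibbs measure. Write $Z,G_\beta,\langle\cdot\rangle$ for the partition function, Gibbs measure and Gibbs average of $L$ on $S$. Write $Z^X,G^X_\beta,\langle\cdot\rangle_X$ for those of $X$.

In the three propositions, $\lambda\ge10$ is arbitrary and $K$ is large enough in terms of $\lambda$. In particular $\lambda\delta\le\frac18$.

**Proposition 2.4.** *There are random variables $R_\zeta\ge0$, $\zeta\in S$, and an event $\Omega_\rho$ of probability $1-O(\rho^{-10})$ with the following properties.*

(a) *On $\Omega_\rho$, $|L_\zeta-X_\zeta|\le R_\zeta$ for all $\zeta\in S$, and*
$$\max_{z\in B_\rho}\sqrt{T_z/\pi}\le\rho+\max_{\zeta\in S}(X_\zeta+R_\zeta)+C_K .$$

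(b) *For $|\beta|\le\lambda$, $\zeta\in S$ and $R\ge0$,*
$$\mathbb E\big[G^X_\beta(\zeta)\mathbf 1\{R_\zeta>R\}\big]\le C_Ke^{-\lambda R}\,\mathbb EG^X_\beta(\zeta).$$

**Proposition 2.5.** *If $\beta_c<|\beta|\le\lambda$, then $\log Z^X(\beta)=|\beta|m(\rho)+O_{\mathbb P}(1)$.*

The role of the covariance is played by the response of the lateness to a perturbation of the capacities on a band of scales:
$$\Gamma(\zeta,\zeta')=\frac d{dv}\Big|_{v=0}L_{\zeta'}\big(\omega(1+vf_\zeta)\big)=\sum_z\omega_zf_\zeta(z)\,\partial_zL_{\zeta'} .$$
A concave function of finitely many variables is differentiable almost everywhere, so $\Gamma$ is almost surely well defined.

**Proposition 2.6.** *For $0<\alpha<1$,*
$$\mathbb E\max_{\zeta,\zeta'\in S}\Big|\Gamma(\zeta,\zeta')-\frac\ell{2\pi}\big(\alpha\wedge q(\zeta,\zeta')\big)\Big|=O(1).$$

### 2.3. The radii from the free energy

Let $\beta_c<|\beta|\le\lambda/3$. Summing Proposition 2.4(b) over $\zeta$ gives
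$$\mathbb E\langle e^{2|\beta|R_\zeta}\rangle_X\le C_K .\tag{2.5}$$
On $\Omega_\rho$, the ratio $Z/Z^X=\langle e^{\beta(L-X)}\rangle_X$ lies between $\langle e^{|\beta|R}\rangle_X^{-1}$ and $\langle e^{|\beta|R}\rangle_X$. By Proposition 2.5,
$$\log Z(\beta)=|\beta|m(\rho)+O_{\mathbb P}(1).\tag{2.6}$$
As $\lambda$ is arbitrary, this holds for all $|\beta|>\beta_c$.

*Proof of Theorem 1.1.* For $\beta>\beta'>\beta_c$,
$$e^{\beta\max_SL}\le Z(\beta)\le e^{(\beta-\beta')\max_SL}Z(\beta').$$
The same inequalities apply to $-L$. Hence (2.6) gives $\max_S(\pm L)=m(\rho)+O_{\mathbb P}(1)$.

Moreover $e^{\beta\max(X+R)}\le Z^X\langle e^{\beta R}\rangle_X$. By Proposition 2.4(a), Proposition 2.5 and (2.5),
$$\max_{z\in B_\rho}\sqrt{T_z/\pi}\le\rho+m(\rho)+O_{\mathbb P}(1).$$

Kolmogorov's maximal inequality gives, uniformly in $|t-\pi\rho^2|\le\rho^{3/2}$,
$$\sqrt{\Pi_t/\pi}-\sqrt{t/\pi}=\frac{\Pi_{\pi\rho^2}-\pi\rho^2}{2\pi\rho}+o_{\mathbb P}(1).\tag{2.7}$$
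The right side is tight. Therefore
$$\min_{z\in S}\sqrt{N_z/\pi}=\rho-m(\rho)+O_{\mathbb P}(1),\qquad \max_{z\in S}\sqrt{N_z/\pi}=\rho+m(\rho)+O_{\mathbb P}(1),$$
and the upper bound in the second relation also holds with $B_\rho$ in place of $S$.

The cluster is connected, so $r_n^+\ge\rho$ if and only if $\min_SN_z\le n$. Also, $\max_SN_z>n$ implies $r_n^-<\rho+1$, and $\max_{B_\rho}N_z\le n$ implies $r_n^-\ge\rho$. Apply these facts with $\rho=r_n\pm m(r_n)+y$, for which $m(\rho)=m(r_n)+o(1)$. Letting $n\to\infty$ and then $y\to\pm\infty$ proves the theorem. ∎

By (2.7), the fields $\hat L$ and $L$ differ on $S$ by a common tight shift and a uniform $o_{\mathbb P}(1)$. It is therefore enough to prove Theorems 1.3 and 1.4 for $L$. The assertion about the free energy is (2.6).

### 2.4. The Bovier–Kurkova technique

Fix $\beta_c<|\beta|\le\lambda/3$, and let $\pm$ be the sign of $\beta$. As in [2], we change the strength of the field on the scales up to $\alpha$. For $|u|\le\frac12$, let
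$$\gamma(u)=\begin{cases}\pi^{-1/2}\sqrt{1+2\alpha u+\alpha u^2},&u\le0,\\[2pt] \pi^{-1/2}(1+\alpha u),&u\ge0.\end{cases}$$

**Lemma 2.7.** *For fixed $u$ and $\varepsilon>0$, with probability tending to one,*
$$\max_{\zeta\in S}|X_\zeta+uX_\zeta(\alpha)|\le(\gamma(u)+\varepsilon)\ell .$$

*Proof.* Let $u\le0$. By Lemma 2.3, $\sum(h_\zeta+uf_\zeta)^2=\frac12\gamma(u)^2\ell+O(1)$ and $\sum h_\zeta^3=O(1)$. By (2.3), the exponential moments at $2/\gamma(u)$ and $-2/\gamma(u)$ are $O(\rho)$. A union bound over $S$ proves the claim.

For $u>0$, it now suffices to show that $\max_S|X_\zeta(\alpha)|\le(\alpha/\sqrt\pi+2\varepsilon)\ell$ for every $\varepsilon>0$. Choose a $\rho^{1-\alpha}$-net of $S$ with $O(\rho^\alpha)$ points. Since $\mathbb Ee^{\beta_c|X_\zeta(\alpha)|}=O(\rho^\alpha)$, the maximum over the net is at most $(\alpha/\sqrt\pi+\varepsilon)\ell$ with probability tending to one.

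If $|\zeta-\zeta'|\le\rho^{1-\alpha}$, then $\sum(f_\zeta-f_{\zeta'})^2=O(1)$ by Lemma 2.3(c). Also $\|f_\zeta\|_\infty=O(\rho^{\alpha-1})$. So $X_\zeta(\alpha)-X_{\zeta'}(\alpha)$ has bounded exponential moments of every fixed order. With probability tending to one, every site therefore differs from its net point by at most $\varepsilon\ell$. ∎

The two branches of $\gamma$ have the same derivative at $0$. This determines the contribution of the band at a Gibbs sample.

**Lemma 2.8.** $\ \mathbb E\big\langle\big|\pm X_\zeta(\alpha)/\ell-\alpha/\sqrt\pi\big|\big\rangle\to0$.

*Proof.* Take $\beta'$ of the same sign as $\beta$, with $\beta_c<|\beta'|<|\beta|$. On $\Omega_\rho$,
$$G_\beta\{\pm L<m(\rho)-\varepsilon\ell\}\le e^{(|\beta|-|\beta'|)(m(\rho)-\varepsilon\ell)}\frac{Z(\beta')}{Z(\beta)},\qquad G_\beta\{R>\varepsilon\ell\}\le\rho^{-|\beta|\varepsilon}\frac{Z^X}{Z}\langle e^{2|\beta|R}\rangle_X .$$
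Both bounds tend to zero in probability. Thus a sample $\zeta$ satisfies $\pm X_\zeta\ge(\gamma(0)-3\varepsilon)\ell$ with probability tending to one. Lemma 2.7 then gives
$$\pm uX_\zeta(\alpha)\le\big(\gamma(u)-\gamma(0)+4\varepsilon\big)\ell .$$
Let $\varepsilon\to0$, and then let $u\to0$ from each side. It follows that $\pm X_\zeta(\alpha)/\ell\to\gamma'(0)=\alpha/\sqrt\pi$ in probability. By (2.3), $\max_S|X_\zeta(\alpha)|/\ell$ is bounded in $L^2$, so the convergence holds in $L^1$. ∎

Let $F$ be a bounded function of the overlaps of $n$ samples. Apply the first identity of (2.3) to a product of $n$ Gibbs weights. This is legitimate because Lemma 2.2 gives $0\le\omega_z\partial_zT_\zeta\le T_\zeta$ and $\mathbb ET_\zeta=O(\rho^2)$. We obtain
$$\mathbb E\langle X_{\zeta_1}(\alpha)F\rangle=\beta\,\mathbb E\Big\langle F\Big(\sum_{j=1}^n\Gamma(\zeta_1,\zeta_j)-n\Gamma(\zeta_1,\zeta_{n+1})\Big)\Big\rangle .$$
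Put $\vartheta=\beta_c/|\beta|$. By Lemma 2.8 and Proposition 2.6, every subsequential limit of the overlap array satisfies, for continuous $F$ and $0<\alpha<1$,
$$n\,\mathbb E\big[F\cdot(\alpha\wedge q_{1,n+1})\big]=\mathbb E\Big[F\cdot\Big((1-\vartheta)\alpha+\sum_{j=2}^n\alpha\wedge q_{1j}\Big)\Big].\tag{2.8}$$
These are identities of Ghirlanda–Guerra type [11].

*Proof of Theorem 1.3.* For $n=1$ and $F=1$, (2.8) reads $\int_0^\alpha\mathbb P(q_{12}>s)\,ds=(1-\vartheta)\alpha$. Hence $\mathbb P(q_{12}>s)=1-\vartheta$ for all $0\le s<1$. This identifies every subsequential limit. ∎

### 2.5. From the identities to Poisson–Dirichlet weights

*Proof of Theorem 1.4.* The triangle inequality gives $q_{12}\ge q_{13}\wedge q_{23}-o(1)$. In a subsequential limit the overlaps are $0$ or $1$, so the relation $q_{ij}=1$ defines an exchangeable partition of $\mathbb N$.

Condition on its restriction to $\{1,\dots,n\}$. By (2.8) and exchangeability, $n+1$ joins a given block of size $k$ with probability $(k-\vartheta)/n$. This is the Chinese restaurant process with parameters $(\vartheta,0)$. Its law is that of the partition obtained by sampling from Poisson–Dirichlet weights of parameter $\vartheta$ [22, Chapters 3–4]. The limit is therefore unique and has the stated form. ∎

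## 3. Linearization at a regular site

This section is deterministic. We let $\omega$ be any capacity field, and define $\xi$ and $X$ from it as before.

### 3.1. No thin tentacles

For a site $x$ and an integer $b$, consider two conditions.

- **(T1)** Every $F\subset B(x,b/2)$ with $|F|\ge b^{3/2}$ has total capacity at least $|F|^2/(100b^2)$.
- **(T2)** Every self-avoiding path of $\lfloor b/4\rfloor$ sites starting at $x$ has total capacity at least $1$.

**Lemma 3.1.** *There are absolute constants $c_1\in(0,1)$ and $b_0$ such that, if $b_0\le b\le|x|$ and* (T1), (T2) *hold, then $\nu_{T_x}(B(x,b/2))\ge c_1b^2$.*

*Proof.* We use an iteration of De Giorgi type. Write $\nu=\nu_{T_x}$ and $U=U_{T_x}$, so that $\Delta U=\nu$ on $B(x,b/2)$. For $j\le b/2$, let $M(j)=\nu(B(x,j))$, and let $V(j)$ be the number of sites of $B(x,j)$ where $U>0$. These sites are full, so (T1) gives
$$V(j)\le b^{3/2}+10b\sqrt{M(j)}.\tag{3.1}$$

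We claim that, for a large absolute constant $C_1$,
$$d\ge C_1\sqrt{V(j)\vee1}\quad\Longrightarrow\quad M(j-3d)\le\tfrac12M(j).\tag{3.2}$$
Let $y\in B(x,j-2d)$ and $B=B(y,2d)$. On $B$ write $U=\phi-g_B\nu$, with $\phi$ harmonic and nonnegative. The expected exit time from $B$ is at most $Cd^2$, so $\sum g_B\nu\le Cd^2\nu(B)$. The function $U$ vanishes at $d^2$ or more sites of $B(y,d)$, and $\phi=g_B\nu$ at those sites. Hence $\min_{B(y,d)}\phi\le C\nu(B)$. Harnack's inequality gives $U\le\phi\le C\nu(B)$ on $B(y,d)$.

Take a cutoff $\chi\ge0$ that equals $1$ on $B(y,d/2)$, is supported in $B(y,3d/4)$, and satisfies $|\Delta\chi|\le Cd^{-2}$. Then
$$\nu(B(y,d/2))\le\sum U\Delta\chi\le Cd^{-2}V(j)\,\nu(B(y,2d)).$$
Summing over $y$ gives $M(j-3d)\le Cd^{-2}V(j)M(j)$, which proves (3.2).

Suppose that $M(b/2)<c_1b^2$. Set $j_0=b/2$ and $j_{i+1}=j_i-3d_i$, where
$$d_i=C_1\big(b^{3/2}+10b^2\sqrt{2^{-i}c_1}\big)^{1/2}.$$
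By (3.1), (3.2) and induction, $M(j_i)\le2^{-i}c_1b^2$. For $I=\lceil2\log_2b\rceil$, with $c_1$ small and $b_0$ large,
$$3\sum_{i<I}d_i\le C\big(b^{3/4}\log b+c_1^{1/4}b\big)\le b/4 .$$
Thus $M(b/4)\le M(j_I)<1$. But a path of full sites joins $x$ to the origin, so (T2) gives $M(b/4)\ge1$. ∎

### 3.2. Regular sites

Fix the absolute constant $\eta=c_1/10^4$. Below, $R_0$ is a large integer depending only on $K$.

Let $x$ be a site with $\rho\le|x|\le3\rho/2$, and let $b$ be an integer with $R_0\le b\le2\eta\rho$. Choose a site $p=p(x,b)\in\mathbb A$ within distance $1$ of $x+bx/|x|$. Define
$$\mathcal I=\{z:|z|\ge|x|-(1+2\eta)b-|z-x|^{1/4}\},\qquad \mathcal O=\{z:|z|\le|x|+2+\eta^{-1}|z-x|^{1/4}\},$$
and
$$k_{x,b}=h_p\mathbf 1_{\mathcal I}+(H_p)_-\mathbf 1_{\mathcal O}.$$

**Lemma 3.2.** *The function $k_{x,b}$ is supported in $B_{3\rho}$, takes values in $[0,\delta]$, and satisfies $\sum k_{x,b}\le(2+3\eta)b$.*

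*Proof.* Only the last claim needs an argument. Let $d=(2+2\eta)b+1$. By Lemma 2.3(b), the sites with $|z|\ge|p|-d$ contribute at most $d+C_K$ to $\sum h_p\mathbf 1_{\mathcal I}$.

The other sites of $\mathcal I$ satisfy $d<|p|-|z|\le d+(2|z-p|)^{1/4}$. By (2.1), at most $Cj^{5/4}$ of them have $j\le|z-p|<2j$. At those sites $h_p\le C_K(d+j^{1/4})j^{-2}$. Summing over $j=d,2d,4d,\dots$ gives at most $C_Kd^{1/4}$.

If $z\in\mathcal O$ and $H_p(z)<0$, then $|z|\ge|p|-C_K$. This forces $|z-x|\ge(\eta b/2)^4\ge4b$, and so $||z|-|p||\le C_K|z-p|^{1/4}$. A dyadic shell at distance $j$ from $p$ contributes at most $C_Kj^{5/4}j^{-7/4}$, and these terms sum to at most $C_K$. Taking $R_0$ large completes the proof. ∎

For $\zeta\in S$ and an integer $R\ge R_0$, let
$$W(z)=\big((\eta R)^4+|z-\zeta|\big)^{1/4}.$$
The function $W/\eta$ is $1$-Lipschitz and equals $R$ at $\zeta$. Also $W(z)\le W(x)+|z-x|^{1/4}$ for all $x,z$. We say that $\omega$ is *$R$-regular at $\zeta$* if the following hold.

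- **(R1)** $|X_p-X_\zeta|\le W(p)$ for all $p\in\mathbb A$.
- **(R2)** For every pair $(x,b)$ as above with $b\ge W(x)/\eta$, we have $\sum\xi k_{x,b}\le\eta b$, and (T1) and (T2) hold.

**Lemma 3.3.** *Suppose that $\omega$ is $R$-regular at $\zeta$, that $|X_\zeta|\le\sqrt\rho$, and that $|L_z|\le\eta\rho$ for all $|z|\le2\rho$. Then $|L_\zeta-X_\zeta|\le R$.*

*Proof.* The upper bound on $L_\zeta$ is (2.4). Suppose, for a contradiction, that $L_\zeta<X_\zeta-R$.

*Step 1: the first exit from a barrier.* Let
$$\mathcal D=\{z:|z|<|\zeta|+W(z)/\eta-R\}.$$
This set contains $B_{|\zeta|}$, is contained in $B_{1.1\rho}$, and does not contain $\zeta$. Choose $x\notin\mathcal D$ with $T_x$ minimal. It has a neighbour in $\mathcal D$, so $\rho\le|x|\le3\rho/2$. Put
$$s=\sqrt{T_x/\pi},\qquad\nu=\nu_{T_x},\qquad b=\lceil X_\zeta+|x|-s\rceil .$$
Since $T_x\le T_\zeta$, we have $s<|\zeta|+X_\zeta-R$. Therefore
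$$b\ge|x|-|\zeta|+R\ge W(x)/\eta .$$
Also $b\le|X_\zeta|+|L_x|+1\le2\eta\rho$. So (R2) applies to $(x,b)$. Let $p,\mathcal I,\mathcal O$ be the associated objects.

*Step 2: the location of the mass.* The support of $\nu$ is within distance $1$ of $\mathcal D$. Since $x\notin\mathcal D$, every site $z$ in it satisfies $|z|\le|x|+2+(W(z)-W(x))/\eta$. Hence $\nu$ is supported in $\mathcal O$, and so is $U_{T_x}$.

If $z\in\mathbb A$ is not full at time $T_x$, then (2.4) and (R1) give
$$|z|\ge s-X_\zeta-W(z)-C_K\ge|x|-b-\eta b-|z-x|^{1/4}-C_K ,$$
so $z\in\mathcal I$. Sites with $|z|>2\rho$ also lie in $\mathcal I$. Sites with $|z|<\rho/2$ are full, by the assumed bound on $L$. Thus $\nu=\omega$ outside $\mathcal I$.

*Step 3: two estimates of $\sum\nu H_p$.* For $R_0$ large, the support of $\Delta H_p$ does not meet $\mathcal O$. By (2.2), $\sum\nu H_p=\pi s^2H_p(0)$. Now $s-|p|$ is within $2$ of $X_\zeta-2b$, and so $(s-|p|)^2/(2|p|)\le1+10\eta b$. Lemma 2.3(b) yields
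$$\sum\nu H_p\le\frac{|p|}2+X_\zeta-2b+11\eta b .\tag{3.3}$$

On the other hand, Step 2 and $0\le\nu\le\omega$ give
$$\sum\nu H_p\ge\sum\omega h_p-\sum\omega k_{x,b}+\sum_{\mathcal I}\nu h_p .$$
The first term is $|p|/2+X_p+O(1)$, which is at least $|p|/2+X_\zeta-2\eta b$ by (R1). By Lemma 3.2 and (R2), $\sum\omega k_{x,b}\le(2+4\eta)b$. On $B(x,b/2)\subset\mathcal I$, Lemma 2.3(a) gives $h_p\ge1/(200b)$. By Lemma 3.1, the last term is then at least $c_1b/200$. Altogether,
$$\sum\nu H_p\ge\frac{|p|}2+X_\zeta-2b-6\eta b+\frac{c_1b}{200}.$$
With (3.3) this gives $c_1/200\le17\eta$, contrary to the choice of $\eta$. ∎

## 4. Regularity under the Gibbs measure: Proofs of Propositions 2.4 and 2.6

The integration by parts in [2] shows that a Gibbs weight biases each band of scales by at most a multiple of its variance. We need a form of this fact for exponential moments.

**Lemma 4.1.** *Let $\mathbb Q$ have a positive density $\Theta$ with respect to $\mathbb P$, depending on finitely many coordinates, with $|\partial_z\log\Theta|\le\kappa(z)\le\frac14$. For finitely supported $k$ with $|k|\le\frac14$, and for every set $F$ of $j$ sites,*
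$$\mathbb E_{\mathbb Q}e^{\sum k\xi}\le\exp\Big(2\sum k^2+2\sum|k|\kappa\Big),\qquad\mathbb Q\Big(\sum_{z\in F}\omega_z\le\tau\Big)\le\frac{(2\tau)^j}{j!}.$$

*Proof.* The Lipschitz bounds on $\log\Theta$ survive integrating out coordinates. Given any set of other coordinates, $\omega_z$ therefore has a density whose logarithmic derivative lies in $[-1-\kappa(z),-1+\kappa(z)]$. So $\omega_z$ lies stochastically between exponential variables of rates $1+\kappa(z)$ and $1-\kappa(z)$.

The conditional mean of $e^{k(z)\xi_z}$ is then at most $e^{-k(z)}/(1-k')$, where $k'=k(z)/(1-\kappa(z)\operatorname{sgn}k(z))$. Its logarithm is at most $2k(z)^2+2|k(z)|\kappa(z)$. Successive conditioning proves the first bound. It also shows that $\omega$ dominates independent exponentials of rate $2$, which proves the second. ∎

Say that $\omega$ is *strongly $R$-regular at $\zeta$* if it is $R$-regular with a factor $2$ to spare. That is, the upper bounds $W(p)$ and $\eta b$ are halved, and the lower bounds on capacities in (T1) and (T2) are doubled. This property is monotone in $R$. Let $R_\zeta$ be the least integer $R\ge R_0$ for which it holds.

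Let $\Omega_\rho$ be the event
$$\max_{|z|\le2\rho}|L_z|\le\frac{\eta\rho}2,\qquad\max_{\zeta\in S}|X_\zeta|\le\ell^2,\qquad\max_{z\in B_{3\rho}}\omega_z\le\ell^2 .$$
For the first condition, use Theorem A.1 at the multiples of $\eta\rho/10$ up to $3\rho$, together with Poisson concentration. For the other two, use (2.3) and union bounds. This gives $\mathbb P(\Omega_\rho^c)=O(\rho^{-10})$.

*Proof of Proposition 2.4.* (a) The first assertion is Lemma 3.3. The second is clear on $\Omega_\rho$ for sites with $|z|<\rho/2$. If $\rho/2\le|z|<\rho$, choose $\zeta\in S$ with $|z-\zeta|\le\rho-|z|+C$. By (2.4) and (R1),
$$\sqrt{T_z/\pi}\le|z|+X_\zeta+R_\zeta+|z-\zeta|^{1/4}+C_K\le\rho+X_\zeta+R_\zeta+C_K .$$

(b) It suffices to treat integers $R\ge R_0$. Let $\mathbb Q$ have density $G_\beta^X(\zeta)/\mathbb EG^X_\beta(\zeta)$. Since
$$\partial_z\log G^X_\beta(\zeta)=\beta\big(h_\zeta(z)-\langle h_{\zeta'}(z)\rangle_X\big),$$
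Lemma 4.1 applies with $\kappa=\lambda\bar h\le\lambda\delta$. Put $\theta=4\lambda/\eta$, and take $K$ so large that $6(\theta^2+\lambda\theta)\delta\le1$. We bound the probability that strong $R$-regularity fails.

Let $p\in\mathbb A$ and $D=|p-\zeta|$. We have $W(p)\ge\frac12(\eta R+D^{1/4})$. Lemma 4.1 with $k=\pm\theta(h_p-h_\zeta)$ and Lemma 2.3(d) give
$$\mathbb Q\big(|X_p-X_\zeta|>W(p)/2\big)\le2\exp\big(-\lambda R-\theta D^{1/4}/4+C_K\log^2(2+D)\big).$$
The sum over $p$ is at most $C_Ke^{-\lambda R}$.

Now consider a pair $(x,b)$ from (R2). Lemmas 3.2 and 4.1 give
$$\mathbb Q\Big(\sum\xi k_{x,b}>\eta b/2\Big)\le\exp\big(-2\lambda b+6(\theta^2+\lambda\theta)\delta b\big)\le e^{-(\lambda+1)b}.$$
The strong form of (T1) fails with probability at most
$$\sum_{j\ge b^{3/2}}\binom{b^2}{j}\frac1{j!}\Big(\frac{j^2}{25b^2}\Big)^j\le\sum_{j\ge b^{3/2}}\Big(\frac{e^2}{25}\Big)^j .$$
The strong form of (T2) fails with probability at most $16^j/j!$, where $j=\lfloor b/4\rfloor$. Both bounds are $O(e^{-(\lambda+1)b})$.

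The constraint $b\ge W(x)/\eta$ forces $b\ge R$ and leaves at most $Cb^8$ choices of $x$. The sum over all pairs is therefore at most $C_Ke^{-\lambda R}$. ∎

*Proof of Proposition 2.6.* Let $R=\lceil\ell^2\rceil$. Let $\Omega'$ be the part of $\Omega_\rho$ on which, for all $\zeta,\zeta'\in S$,
$$R_{\zeta'}\le R\qquad\text{and}\qquad\Big|\sum\xi f_\zeta h_{\zeta'}\Big|\le1 .$$
For the first condition use Proposition 2.4(b) with $\beta=0$. For the second use (2.3) with $k=\pm\ell^2f_\zeta h_{\zeta'}$, recalling that $\|f_\zeta\|_\infty=O(\rho^{\alpha-1})$. This gives $\mathbb P(\Omega')=1-O(\rho^{-10})$.

On $\Omega'$, consider $\omega^v=\omega(1+vf_\zeta)$ for $|v|\le\ell^2$. Its linear field is $X_p^v=X_p+v\sum\omega f_\zeta h_p$. We check the hypotheses of Lemma 3.3 for $\omega^v$ at $\zeta'$.

With $D=|p-\zeta'|$, Lemma 2.3(d) shows that $X_p-X_{\zeta'}$ changes by at most
$$\ell^4\sum f_\zeta|h_p-h_{\zeta'}|\le C_K\ell^6\min(1,\rho^{\alpha-1}D)\le\tfrac12D^{1/4}.$$
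So (R1) holds. Each sum $\sum\xi k_{x,b}$ changes by $O(\ell^4\rho^{\alpha-1}b)$, and $\omega^v/\omega=1+o(1)$ uniformly. So (R2) holds. By Lemma 2.2, all arrival times change by a factor $1+o(1)$, which preserves the bound $|L_z|\le\eta\rho$. Finally $|X^v_{\zeta'}|=O(\ell^5)$.

Lemma 3.3 now gives
$$\Big|L_{\zeta'}(\omega^v)-X_{\zeta'}-v\sum\omega f_\zeta h_{\zeta'}\Big|\le R\qquad(|v|\le\ell^2).$$
The function $v\mapsto L_{\zeta'}(\omega^v)$ is concave. Its derivative at $0$ therefore lies between its difference quotients at $\ell^2$ and $-\ell^2$. Hence
$$\Big|\Gamma(\zeta,\zeta')-\sum f_\zeta h_{\zeta'}\Big|\le2R/\ell^2+1\le4\qquad\text{on }\Omega' .$$

On the whole probability space, monotonicity and homogeneity give $|\Gamma(\zeta,\zeta')|\le\sqrt{T_{\zeta'}}$. Since $\mathbb E\sum_ST_{\zeta'}=O(\rho^3)$, the complement of $\Omega'$ contributes $o(1)$ by the Cauchy–Schwarz inequality. Lemma 2.3(c) completes the proof. ∎

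## 5. The free energy of the linear field: Proofs of Proposition 2.5 and Theorem 1.2

Let $d\in\{1,2\}$. Let $x\mapsto p(x)$ be a piecewise constant map from $(0,1]^d$ to $\mathbb A$ such that
$$1+|p(x)-p(x')|\asymp1+\rho|x-x'| .\tag{5.1}$$
Let $Y=Y_\ell/\sqrt{2\pi}$, where $Y_\ell$ is the Gaussian field of Theorem A.3, independent of $\omega$. By Lemma 2.3(c),
$$J(x,x'):=\sum\omega h_{p(x)}h_{p(x')}-\mathbb E[Y(x)Y(x')]=\sum\xi h_{p(x)}h_{p(x')}+O(1).$$
For $0\le v\le1$, set
$$\Phi_v=\log\Big(\rho^d\int_{(0,1]^d}e^{\beta(\sqrt vX_{p(x)}+\sqrt{1-v}\,Y(x))}dx\Big)-|\beta|m_d,\qquad m_d=\frac1{\sqrt{2\pi}}\Big(\sqrt{2d}\,\ell-\frac{3\log\ell}{2\sqrt{2d}}\Big).$$
Note that $m_1=m(\rho)$ and $m_2\sim\sqrt{2/\pi}\,\ell$. By Theorem A.3, $\Phi_0$ is tight when $|\beta|>2\sqrt{\pi d}$.

Let $\langle\cdot\rangle_v$ be the associated Gibbs average. Integrate by parts in $Y$, and in $\omega$ by (2.3). For smooth $\psi$ with bounded derivatives, this gives
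$$\frac d{dv}\mathbb E\psi(\Phi_v)=\frac{\beta^2}2\mathbb E\Big[\psi'(\Phi_v)\langle J(x,x)\rangle_v+(\psi''-\psi')(\Phi_v)\langle J(x,x')\rangle_v\Big].$$
For $y\ge1$, choose $0\le\psi\le1$ equal to $0$ on $[-y,y]$ and to $1$ outside $[-2y,2y]$, with $|\psi'|+|\psi''|\le C/y$. Then
$$\mathbb P(|\Phi_1|>2y)\le\mathbb P(|\Phi_0|>y)+\frac{C\beta^2}y\sup_v\mathbb E\big\langle|J(x,x)|+|J(x,x')|\big\rangle_v .\tag{5.2}$$

*Proof of Proposition 2.5.* It suffices to treat the two halves of $S$ separately. List the sites of one half as $\zeta_1,\dots,\zeta_n$ in order of argument, and put $p(x)=\zeta_{\lceil nx\rceil}$. An arc of length $j\ge C$ carries a number of sites of $S$ comparable to $j$, so (5.1) holds.

Fix $Y,x,x'$, and tilt $\mathbb P$ by the product of the Gibbs densities at $x$ and $x'$. Lemma 4.1 applies to the normalized tilt with $\kappa=2\lambda\bar h$. For $k=\pm h_{p(x)}h_{p(x')}$, Lemma 2.3(a) and (d) give $\sum k^2+\sum|k|\bar h\le C_K$. So $|J(x,x')|$ has bounded mean under the tilt, and so does $|J(x,x)|$.

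Averaging over $Y,x,x'$ shows that the supremum in (5.2) is at most $C_K$. Thus $\Phi_1$ is tight, which is the claim. ∎

*Proof of Theorem 1.2.* Fix a small $\varepsilon>0$ and take $\lambda\ge10/\varepsilon$. Proposition 2.4 with $\rho=|p|$ and $\beta=0$ gives
$$\mathbb P\big(|L_p-X_p|>\varepsilon\log|p|\big)=O(|p|^{-10}).\tag{5.3}$$
By the law of the iterated logarithm for $\Pi$, almost surely $\hat L_p-L_p=o(\log|p|)$.

*Upper bound.* With $\theta=2\sqrt{2\pi}$, (2.3) and Lemma 2.3 give $\mathbb Ee^{\theta|X_p|}=O(|p|^2)$. Hence
$$\mathbb P\big(|X_p|>(\sqrt{2/\pi}+\varepsilon)\log|p|\big)=O(|p|^{-2-\theta\varepsilon}).$$
This and (5.3) are summable over $\mathbb Z^2$. Since $\varepsilon$ is arbitrary, the Borel–Cantelli lemma gives $|\hat L_p|\le(\sqrt{2/\pi}+o(1))\log|p|$ almost surely. As $p\in A(n)$ exactly when $|p|+\hat L_p\le r_n$, both upper bounds follow.

*Lower bound.* Let $\rho$ be an even integer, $d=2$ and $|\beta|=4/\varepsilon$. Put
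$$p(x)=\big(\rho+\lceil\rho x_1/2\rceil,\ \lceil\rho x_2/2\rceil\big).$$
Apply (2.3) to $k=\pm h_ph_{p'}/(2\delta^2)$ and sum over the $O(\rho^4)$ pairs. This gives $\mathbb E\max|J|\le C\delta^2\ell+C_K$.

By (5.2) with $y=\ell$, we have $\Phi_1\ge-2\ell$ with probability at least $1-C\beta^2\delta^2-o(1)$. On this event $\max_x(\pm X_{p(x)})\ge m_2-\varepsilon\ell$, where $\pm$ is the sign of $\beta$. By (5.3), with the same lower bound on the probability,
$$\max_{p\in\mathbb A}(\pm L_p)\ge\big(\sqrt{2/\pi}-3\varepsilon\big)\ell .$$
This last event does not involve $K$, and $\delta\to0$ as $K\to\infty$. Its probability therefore tends to one. Almost surely it occurs for infinitely many $\rho$, for each sign. Take $n=N_p$ at an early site and $n=N_p-1$ at a late site, and let $\varepsilon\to0$. ∎

## Appendix

### A.1. Quoted results

We use Harnack's inequality and the expansion $a(z)=\frac2\pi\log|z|+\mathrm{const}+O(|z|^{-2})$; see [17, Chapters 4 and 6]. We also use three theorems.

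**Theorem A.1** ([12]). *For every $\gamma$ there is $c$ such that, for large $r$, the inclusions $B_{r-c\log r}\subset A(\lfloor\pi r^2\rfloor)\subset B_{r+c\log r}$ hold with probability at least $1-r^{-\gamma}$.*

**Theorem A.2** ([18]). *There is an absolute constant $c$ with the following property. The final mass distribution $w_s$ of the divisible sandpile started from mass $\pi s^2$ at the origin satisfies $\mathbf 1_{B_{s-c}}\le w_s\le\mathbf 1_{B_{s+c}}$. Moreover $\sum w_sH=\pi s^2H(0)$ whenever $\Delta H=0$ on $B_{s+c}$.*

**Theorem A.3** ([19], with [9] for positivity). *Let $\mathsf k\ge0$ be a smooth, compactly supported covariance function on $\mathbb R^d$ with $\mathsf k(0)=1$. Let $Y_\ell$ be the centred Gaussian field with covariance $\int_0^\ell\mathsf k(e^s(x-x'))\,ds$. For $\gamma>\sqrt{2d}$, the variable*
$$e^{d\ell}\int_{[0,1]^d}\exp\Big\{\gamma\Big(Y_\ell(x)-\sqrt{2d}\,\ell+\frac{3\log\ell}{2\sqrt{2d}}\Big)\Big\}\,dx$$
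*converges in law, as $\ell\to\infty$, to an almost surely finite and positive limit.*

On $[0,1]^d$, the covariance of $Y_\ell$ equals $\ell-\log(1+e^\ell|x-x'|)+O(1)$.

### A.2. Proof of Lemma 2.3

(a) We have
$$P_p(z)=\frac1\pi\,\frac p{|p|}\cdot\frac{p-z}{|p-z|^2}-\frac1{2\pi|p|}.\tag{A.1}$$
For $|z-p|\ge3K$, the expansion of $a$ and Taylor's formula give $|H_p-P_p|\le CK|z-p|^{-2}$. For $|z-p|<3K$, every value of $a$ in the definition of $H_p$ is at most $C\log K$. Together with (A.1), this proves the three bounds. The claim about the sign follows from $|P_p(z)|\ge||p|-|z||/(2\pi|z-p|^2)$.

(b) By (a), $H_p(0)=1/(2\pi|p|)+O(\rho^{-2})$, which is the first assertion. The function $H_p$ is harmonic on $B_{|p|}$. For $s\le|p|-c$, Theorem A.2 therefore gives
$$\sum w_sH_p=\frac{s^2}{2|p|}+O(1).$$
Take $s=|p|-c$. Then $h_p-w_sH_p$ is supported in an annulus of width $C_K$, where it is $O((1+|z-p|)^{-2})$. Its sum is $O(1)$ by (2.1), which proves the second assertion. For the third, take $s=|p|-d-c$ and note that
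$$\sum_{|z|\ge|p|-d}h_p(z)\le\sum h_p-\sum w_sH_p=\frac{|p|^2-s^2}{2|p|}+O(1)\le d+C_K .$$

(c) Let $\rho/4\le s\le(|p|\wedge|p'|)-1$. In $\sum_{B_s}h_ph_{p'}$, replace $h$ by $P$, and then replace the sum by an integral over the disc. By (a) and $|\nabla P_p|\le C|z-p|^{-2}$, the interior errors are at most
$$C_K\sum_z\big((1+|z-p|)^{-3}+(1+|z-p'|)^{-3}\big)=O(1).$$
Any centred annulus of bounded width contributes $O(1)$ by (2.1), which covers the boundary error.

Let $\varphi$ be the angle between $p$ and $p'$, and let $w_0=s^2/(|p||p'|)$. By the Fourier series of the Poisson kernel, the integral equals
$$\frac1{4\pi}\int_0^{w_0}\Big(1+2\sum_{j\ge1}w^j\cos j\varphi\Big)dw=-\frac1{2\pi}\log|1-w_0e^{i\varphi}|+O(1).$$
Here $|1-w_0e^{i\varphi}|\asymp(|p|+|p'|-2s+D)/\rho$. The choice $s=(|p|\wedge|p'|)-1$ gives the first formula, since the rest of the support of $h_ph_{p'}$ lies in an annulus of width $C_K$. The choice $s=\rho-\rho^{1-\alpha}$ gives the second.

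(d) By (a), $\bar h(z)\le C_K/(1+||z|-\rho|)$. By (2.1), the sum of $\bar h$ over any disc of radius $j\ge1$ is at most $C_Kj\log(2j)$. Summing over dyadic shells about $p$ gives $\sum h_p^2\bar h\le C_K$.

For the bounds on $g$ we may assume $D\ge1$. The function $g$ is supported in $B_{3\rho}$. By (a) and (A.1),
$$g(z)\le\frac{C_K}{1+|z-p|}+\frac{C_K}{1+|z-p'|}\quad\text{for all }z,\qquad g(z)\le\frac{C_KD}{|z-p|^2}\quad\text{for }|z-p|\ge2D .$$
Use the first bound on $B(p,2D)$ and the second outside it. Summation over dyadic shells about $p$ and $p'$ gives the stated estimates. ∎
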